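\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T_R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\pa}{\partial}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\sD}{\mathsf D}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\fe}{\mathfrak e}
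\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf Rogue waves in three-dimensional random seas:\\ a proof of the Tayfun law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the probability of rogue waves for the three-dimensional pure gravity water waves equations in deep water. The initial datum is a homogeneous Gaussian sea of amplitude $\eps$, with a continuous directional spectrum, on a torus whose size is a large power of $1/\eps$. We prove that high crests follow the non-Gaussian law proposed by Tayfun. The law is exact up to a factor $1+o(1)$ for heights up to $\eps^{1/2+}$, and it gives the first correction to the large deviation rate for heights up to an arbitrarily small power of $\eps$. In particular, Gaussian theory underestimates the probability by an unbounded factor once the height is much larger than $\eps^{2/3}$. We also prove that, conditionally on a rogue wave, the surface has the ``NewWave'' shape of a linearly focusing wave group. These results hold on times longer than the Benjamin--Feir time $\eps^{-2}$. The proof uses Gaussian isoperimetry to write an exceptional sea as a typical one plus a perturbation of small energy, and then shows that typical seas are stable under such perturbations.
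\end{abstract}

\tableofcontents

\section{Introduction}

How often does the sea produce a crest several times higher than the surrounding waves? The classical answer \cite{LH52} treats the elevation as a Gaussian field. If its standard deviation is $\sigma\eps$, the level $h$ is exceeded with probability about $\exp(-h^2/2\sigma^2\eps^2)$. Observed crests are higher than this predicts. Oceanographers therefore add the second-order bound waves \cite{LH63,Tay,FT}, which raise a Gaussian crest of height $h_1$ to
\begin{equation}\label{tayfun}
h=h_1+\tfrac12\bar k\,h_1^2 ,
\end{equation}
where $\bar k$ is a mean wavenumber. The resulting distribution is the \emph{Tayfun law}.

Its derivation truncates an expansion and postulates that the first term stays Gaussian. Neither step is harmless for rare events, and the second is disputed. Four-wave interactions act on the time $\eps^{-2}$, and through the Benjamin--Feir instability they can make the tails much heavier \cite{Jan,DGV}. The formal analysis of Alber \cite{Alb} and the study of measured events in \cite{Fed} suggest that broad-band seas escape this instability, so that their rogue waves come from dispersive focusing enhanced by bound waves.

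The rigorous theory began with the cubic NLS equation \cite{GGKS}; see also \cite{Gra,BG}. For the water waves equations, Berti, Grande, Maspero and Staffilani \cite{BGMS} proved the Gaussian large deviation principle for a one-dimensional surface on the unit circle, up to times $h^{-3+}$ if $h\ge\eps^{2/5-}$ and $h^{-5/2+}$ otherwise. Their result identifies the leading term of the logarithm of the probability, and it rests on the integrability of the quartic normal form. The seas of oceanography have a two-dimensional surface, a continuous spectrum, and a total energy that grows with their area. The correction \eqref{tayfun} is also invisible at leading logarithmic order.

The goal of this paper is to prove the Tayfun law in that setting. Roughly, our main result says the following.

\medskip
$\bullet$ \emph{Let $\eta$ be the surface of the three-dimensional water wave issued from a homogeneous Gaussian sea of standard deviation $\sigma\eps$. For $\eps\le h\le\eps^{1/2+}$ and $\eps^{-1/2}\le t\le\eps^{-2-c}$,}
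\begin{equation}\label{informal}
\P\big(\eta(t,x)\ge h\big)=(1+o(1))\;\overline\Phi\Big(\frac{\sqrt{1+2\bar kh}-1}{\bar k\,\sigma\eps}\Big),
\end{equation}
\emph{where $\overline\Phi$ is the tail of the standard normal law and $c>0$.}
\medskip

The events in question have probability as small as $\exp(-\eps^{-2+})$, so the quasilinear flow must be controlled outside a still smaller set. The long time theory of \cite{GMS,Zhe,IPT} requires small total energy and does not apply. Deng, Ionescu and Pusateri \cite{DIP} constructed random solutions of large energy for a one-dimensional surface, up to time $\eps^{-8/3+}$, and indicated that their method would reach $\eps^{-2}$ in three dimensions. They bound the exceptional set but do not identify the law of high crests.

\subsection{Main results}

Let $\T=(\R/2\pi R\mathbb Z)^2$. The fluid occupies $\{(x,y)\in\T\times\R: y<\eta(t,x)\}$, and $\psi$ is the trace of the velocity potential on the surface. With gravity equal to one, the equations are \cite{CS}
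\begin{equation}\label{ww}
\pa_t\eta=G(\eta)\psi,\qquad
\pa_t\psi=-\eta-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)},
\end{equation}
where $G(\eta)$ is the Dirichlet--Neumann operator. We use the unknown $u=\eta+i\Lambda\psi$, with $\Lambda=|D|^{1/2}$. It has zero mean, and the linearized equation is $\pa_tu+i\Lambda u=0$.

\paragraph{Random initial data.} Fix a Schwartz function $S\ge0$ on $\R^2$, not identically zero, and let
\begin{equation}\label{data}
u_0(x)=\frac\eps R\sum_{k\in R^{-1}\mathbb Z^2\setminus\{0\}}\sqrt{2S(k)}\,g_k\,e^{ik\cdot x},
\end{equation}
where the $g_k$ are independent complex Gaussians with $\E|g_k|^2=1$. Set
\begin{equation}\label{kbar}
\sigma^2=R^{-2}\sum_{k\ne0}S(k),\qquad
\bar k=\sigma^{-4}R^{-4}\sum_{k,k'\ne0}\mathcal K(k,k')S(k)S(k').
\end{equation}
Here $\mathcal K$ is the second-order kernel of \cite{LH63}. If $\omega=|k|^{1/2}$, $\omega'=|k'|^{1/2}$ and $\vartheta$ is the angle between $k$ and $k'$, then
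\begin{equation}\label{kernel}
\mathcal K=\omega^2+\omega'^2-\omega\omega'\cos\vartheta
-\frac{\omega\omega'(1-\cos\vartheta)(\omega+\omega')^2}{(\omega+\omega')^2-|k+k'|}
-\frac{\omega\omega'(1+\cos\vartheta)(\omega-\omega')^2}{|k-k'|-(\omega-\omega')^2},
\end{equation}
the last term being zero for $k=k'$. We check in Appendix \ref{app:kernel} that $\mathcal K\ge\frac3{10}\min(|k|,|k'|)$. Hence $\sigma$ and $\bar k$ have positive limits as $R\to\infty$.

\paragraph{The Gaussian model.} We compare $\eta$ with the stationary Gaussian field
\begin{equation}\label{model}
\eta_1=\Re u_1,\qquad u_1(t)=e^{-it\tL}u_0,\qquad \tL=\Lambda+\eps^2\Gamma(D).
\end{equation}
The real deterministic symbol $\Gamma$, defined in \eqref{Gamma}, is the mean nonlinear frequency shift. For every $t$, the field $\eta_1(t,\cdot)$ has the law of $\eta(0,\cdot)$, and its variance is $\sigma^2\eps^2$. For a compact set $\sD\subset[0,T]\times\T$, consider the event
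$$
\mathfrak R_\sD(h)=\big\{\text{\eqref{ww}, \eqref{data} has a smooth solution on $[0,T]$, and }\max\nolimits_\sD\eta\ge h\big\}.
$$

\begin{thm}[\bf Tayfun law]\label{thm:main}
Let $A\ge3$ and $\kappa,\theta\in(0,\frac1{10})$. There are $c,\eps_0>0$ such that the following holds for $\eps<\eps_0$, $\eps^{-3}\le R\le\eps^{-A}$ and $T=\eps^{-2-c}$. Let $t_0\in[0,T]$, let $\sD\subset[t_0,T]\times\T$ be compact and nonempty, let $\eps\le h_1\le\eps^\kappa$, and put $h=h_1+\frac12\bar kh_1^2$. Then
\begin{equation}\label{main}
\Big|\log\frac{\P(\mathfrak R_\sD(h))}{\P(\max_\sD\eta_1\ge h_1)}\Big|\le\eps^{-\theta}\,\frac{h_1^2}{\eps^2}\,\fe,
\qquad \fe:=\eps+h_1^2+\frac{h_1}{1+t_0}.
\end{equation}
\end{thm}

\begin{cor}\label{cor:main}
Take $\theta=\kappa/2$. As $\eps\to0$, uniformly in the other parameters:
\begin{itemize}
\item[(i)] If $h_1\le\eps^{\frac12+\kappa}$ and $t_0\ge\eps^{-\frac12}$, then $\P(\mathfrak R_\sD(h))=(1+O(\eps^\kappa))\,\P(\max_\sD\eta_1\ge h_1)$. In particular \eqref{informal} holds.
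\item[(ii)] If $h_1\ge\eps^{1-\kappa}$ and $\sD=\{(t,x)\}$ with $t\ge\eps^{-\kappa}$, then
$$
\P(\mathfrak R_\sD(h))=\overline\Phi\Big(\frac h{\sigma\eps}\Big)\exp\Big((1+o(1))\frac{\bar k\,h^3}{2\sigma^2\eps^2}\Big).
$$
\item[(iii)] If $h_1\ge\eps^{1-\kappa}$, then $\log\P(\mathfrak R_\sD(h))=-(1+o(1))\,h^2/(2\sigma^2\eps^2)$ for every $\sD$.
\end{itemize}
\end{cor}

Some comments are in order.
\begin{enumerate}
\item {\sc Failure of the Gaussian law.} In the range of (ii), the Gaussian prediction is asymptotically correct if and only if $h\ll\eps^{2/3}$. For $h\gg\eps^{2/3}$ the true probability is larger by an unbounded factor. To our knowledge this is the first derivation of a non-Gaussian crest law from \eqref{ww}.

\item {\sc Regions of space-time.} The set $\sD$ is arbitrary. By (i), known asymptotics for the maximum of a Gaussian field over a transect, an area or a time window transfer to \eqref{ww}, prefactors included, through the substitution \eqref{tayfun}.

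\item {\sc Comparison with \cite{BGMS}.} Item (iii) is the large deviation principle of \cite{BGMS} for a homogeneous three-dimensional sea. It holds for $h=\lambda_0\eps^{1-\delta}$ with any $\delta\in(0,1)$. The time $T$ exceeds $h^{-3}$ when $\delta\ge\frac13$, and any given power of $1/h$ when $\delta$ is close to $1$. The geometries differ, so neither result contains the other.

\item {\sc Timescale and limitations.} Since $T\gg\eps^{-2}$, the Benjamin--Feir mechanism has had time to act, and the theorem shows that it leaves no trace at this accuracy. The exponent $c$ is small, and we do not approach the kinetic time $\eps^{-4}$. The spectrum is fixed as $\eps\to0$, so seas whose bandwidth shrinks with $\eps$ are not covered. The term $h_1/(1+t_0)$ in $\fe$ reflects the absence of bound waves at $t=0$.
\end{enumerate}

Our second result identifies the mechanism. Let
$$
\Psi(t,x)=\sigma^{-2}R^{-2}\sum_{k\ne0}S(k)\cos\big(k\cdot x-|k|^{1/2}t\big).
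$$
This is the linear wave group whose phases all agree at the origin. It describes Gaussian fields near high maxima \cite{Lin,Boc}, and engineers call it the NewWave \cite{TAH}.

\begin{thm}[\bf Shape of rogue waves]\label{thm:shape}
In the setting of Theorem \ref{thm:main}, let $h_1\ge\eps^{1-\kappa}$. Conditionally on $\mathfrak R_\sD(h)$, with probability at least $1-\eps$, every $(t_*,x_*)\in\sD$ with $\eta(t_*,x_*)\ge h$ satisfies
$$
\sup_{[0,T]\times\T}\big|\eta(t,x)-h\,\Psi(t-t_*,x-x_*)\big|\lesssim\eps^{\kappa/5}h .
$$
\end{thm}

In \cite{BGMS}, phase synchronization is shown to achieve the optimal exponential rate. Theorem \ref{thm:shape} says that, in a homogeneous sea, all other routes to a rogue wave are together negligible.

\subsection{Ideas of the proof}

\noindent{\bf Isoperimetry.} We construct a set of \emph{typical} seas of probability at least $\frac12$. By Borell's inequality \cite{Bor}, outside an event of probability $e^{-H^2/\eps^2}$ the datum is a typical sea plus a perturbation of Sobolev norm $O(H)$. No large deviation estimate for multilinear terms is then needed. The perturbation is much higher than the sea, but it has small energy and disperses. We control it by the Strichartz estimate in $L^2_tL^\infty_x$, as in \cite{Zhe}.

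\smallskip
\noindent{\bf Stability of a typical sea.} After a normal form, the linearization at a typical sea has size $\eps^2$, so Gronwall's lemma fails for $t\gg\eps^{-2}$. Most of this operator averages out, by a random matrix estimate \cite{HP,DNY}. The rest describes slow modulations of the wave action. It does not average out, but it is nearly nilpotent: a change of action shifts the phases, and a phase shift does not change the action. This is a form of Alber's stability. It is akin to the cancellation of irregular chains in \cite{DH,DIP}.

\smallskip
\noindent{\bf High frequencies.} As in \cite{DIP}, an energy estimate in a high Sobolev norm allows us to truncate at a low frequency and to lose derivatives afterwards. We remove the cubic terms from the energy identity by a normal form. We then show that the principal quartic term has zero mean, by reversibility, and average it in time.

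\smallskip
\noindent{\bf The crest law.} These steps show that $\eta$ equals $\eta_1$ plus its bound waves, up to an error far below $h^2$. A Gaussian regression shows that the bound waves contribute $\frac12\bar kh_1^2$ at a high crest.

\paragraph{Organization.} Part \ref{partI} contains the deterministic tools. In Part \ref{partII} we state the approximation Theorem \ref{thm:approx}, deduce the main results from it, and prove it. The energy identity is proved in Appendix \ref{app:energy}, and the kernel \eqref{kernel} is treated in Appendix \ref{app:kernel}.

\paragraph{Notation.} We write $f=\sum\hat f(k)e^{ik\cdot x}$, $f^+=f$, $f^-=\bar f$, $\|f\|_q=\|f\|_{L^q}$, $\|f\|=\|f\|_2$ and $\Lambda(k)=|k|^{1/2}$. Linear and multilinear maps may conjugate their arguments, and $d$ denotes the differential. We fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Put
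$$
L=\eps^{-c},\qquad T=L\eps^{-2},\qquad K=L^{200},\qquad \Pi=\chi(D/K).
$$
The letter $C$ denotes \emph{absolute} constants. We take $c$ so small that each factor $L^C$ below is smaller than $\eps^{-\min(\theta,\,\kappa/20,\,1/1000)}$. We then fix $p>2$ with $\eps^{-2A/p}\le L$, and a large integer $N$. We set
$$
s=20N,\qquad m=15N,\qquad |f|_q=\|f\|_{W^{m,q}},\qquad Y=W^{m,p},
$$
so that $\|f\|_Y\lesssim L|f|_\infty$. Implicit constants depend on these choices and on $S$, but not on $\eps$ or $R$. We always assume that $\eps$ is small.

\part{Deterministic water waves on large tori}\label{partI}

\section{Energy identity, normal form and dispersion}

Smooth data that are small in $Y$ launch a unique smooth solution of \eqref{ww}, and it continues as long as it stays small in $Y$. This is the local theory \cite{Wu,Lan,ABZ}, which we use only at fixed $R$.

\subsection{The energy identity}

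Let $\Op(\mathsf a)f=\sum_\xi\mathsf a(x,\xi)\hat f(\xi)e^{i\xi\cdot x}$, and let $[\mathsf a]_r$ be a seminorm of the class $S^r_{1,0}$, involving a large but absolute number of derivatives. The usual boundedness, composition and adjoint theorems hold on $\T$ uniformly in $R\ge1$.

\begin{prop}[\bf Energy identity]\label{prop:energy}
There is $\delta_0>0$, independent of $R$, with the following property. To each smooth solution with $\|u\|_Y\le\delta_0$ one can attach a function $U(t,x)$ and a number $E(t)\in[\frac12\|U\|^2,2\|U\|^2]$ such that, with $\ell=\|u\|_{H^{s-N+1}}$,
\begin{equation}\label{equiv}
\|u\|_{H^{s-1}}\lesssim\|U\|+\|u\|,\qquad \|U\|\lesssim\|u\|_{H^{s+1}},\qquad \|U\|_{H^{-N}}\lesssim\ell,\qquad \|u(t)\|\lesssim\|u(0)\|,
\end{equation}
\begin{equation}\label{energy}
\frac{dE}{dt}=\Re\la\Op(\nu[u])U,U\ra+O\Big(\|u\|_Y^3\|U\|^2+\|u\|_Y^2\|U\|\|U\|_{H^{-1/2}}+\|U\|\ell\Big).
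\end{equation}
Here
$$
\nu[u](x,\xi)=i(1-\chi(\xi))\sum_{\iota_1,\iota_2=\pm}\sum_{k_1,k_2}\nu_{\iota_1\iota_2}\big(k_1,k_2,\tfrac\xi{|\xi|}\big)\,\widehat{u^{\iota_1}}(k_1)\widehat{u^{\iota_2}}(k_2)e^{i(k_1+k_2)\cdot x},
$$
the coefficients $\nu_{\iota_1\iota_2}$ are real and smooth in $\xi$, and $[\nu[u]]_0\lesssim\|u\|_Y^2$ with any number of $\xi$-derivatives. Moreover, for any symbol $\mu(t,x,\xi)$ of order zero,
\begin{equation}\label{weight}
\frac d{dt}\la\Op(\mu)U,U\ra=\la\Op(\pa_t\mu)U,U\ra+O\Big([\mu]_0\|U\|\big(\|u\|_Y\|U\|+\|U\|_{H^{-1/2}}+\ell\big)\Big).
\end{equation}
\end{prop}

The point is that no $L^2$-based norm is assumed to be small. The proof is in Appendix \ref{app:energy}.

\subsection{The normal form}

Write \eqref{ww} as $\pa_tu+i\Lambda u=X(u)=\sum_{n\ge2}X_n(u)$. By Lemma \ref{lem:DN}, $X$ is analytic from a ball of $W^{m+10,p}$ to $W^{m,p}$, uniformly in $R$. By the recursion of \cite{CS}, $X_n$ is a finite sum of compositions of products with the multipliers $|D|,\nabla,\Lambda,\nabla\Lambda^{-1}$. The total order is $n-\frac12$, and the last operation is always a multiplier. The symbol of $X_n$ is purely imaginary. Indeed, gradients occur in pairs, and the nonlinear terms of the two equations are respectively linear and quadratic in $\psi=\Lambda^{-1}\Im u$. In particular
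$$
X_2(u)=G_1(\eta)\psi+\tfrac i2\Lambda\big((|D|\psi)^2-|\nabla\psi|^2\big),\qquad G_1(\eta)\psi=-\dv(\eta\nabla\psi)-|D|(\eta|D|\psi).
$$
If $\eta$ has frequency $\varpi$ and $\psi$ has frequency $\xi$, the symbol of $G_1$ is
\begin{equation}\label{null}
(\varpi+\xi)\cdot\xi-|\varpi+\xi||\xi|=\tfrac12\big(|\varpi+\xi|-|\xi|\big)^2-\tfrac12|\varpi|^2 .
\end{equation}

Call an $n$-linear map \emph{admissible} if it is a finite sum of maps
$$
\int\mathsf k(y_1,\dots,y_n)\prod_j f_j^{\pm}(x-y_j)\,dy,\qquad \|\mathsf k\|_{L^1}\lesssim K^{2(n-1)} .
$$
Admissible maps are stable under composition. They satisfy H\"older's inequality, with constant $O(K^{2(n-1)})$, in the norms $\|\cdot\|_q$ and $|\cdot|_q$ for all $q\in[1,\infty]$. The maps $\cN_n(f)=\Pi X_n(\chi(D/2K)f)$ are admissible.

Let $-i\mathsf n(k_1,k_2)$ be the symbol of $\cN_2$ for the signs $\iota_1,\iota_2$. Put $k=k_1+k_2$ and $\Omega_2=\Lambda(k)-\iota_1\Lambda(k_1)-\iota_2\Lambda(k_2)$. Use as variables the smallest $\varpi$ of the three vectors $k,k_1,k_2$ and a second one $\xi$. Concavity of the square root and \eqref{null} give, as in \cite{GMS},
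\begin{equation}\label{symb2}
|\Omega_2|\gtrsim|\varpi|^{\frac12},\qquad
|\pa_\varpi^\alpha\pa_\xi^{\alpha'}\Omega_2|\lesssim\frac{|\Omega_2|}{|\varpi|^{|\alpha|}|\xi|^{|\alpha'|}},\qquad
|\pa_\varpi^\alpha\pa_\xi^{\alpha'}\mathsf n|\lesssim\frac{K|\varpi|^{\frac12}}{|\varpi|^{|\alpha|}|\xi|^{|\alpha'|}} .
\end{equation}
Let $\cB$ be the quadratic map with real symbol $\beta=-\mathsf n/\Omega_2$, set to zero when $\varpi=0$. Each dyadic block of $\beta$ has a kernel of $L^1$ norm $O(K)$, and only $O(\log^2R)$ blocks meet the lattice. So $\cB$ is admissible. It produces the bound waves: $(\pa_t+i\Lambda)\cB(f)=\cN_2(f)$ whenever $(\pa_t+i\Lambda)f=0$.

\begin{prop}[\bf Normal form]\label{prop:NF}
There is a polynomial $\cC=\sum_{n=3}^{n_*}\cC_n$, with admissible terms taking values at frequencies $|k|\le2K$ and with $\cC_3(f)=\cN_3(f)-d\cB(f)\cN_2(f)$, such that the following holds. If a solution satisfies $|u|_\infty\le2\eps^{\kappa/2}$ and $\|u-\Pi u\|_{H^{m+20}}\le R^{-10}$, then $w=\Pi u-\cB(\Pi u)$ solves
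\begin{equation}\label{NF}
\pa_tw+i\Lambda w=\cC(w)+e,\qquad |e|_2\le\eps^{10}.
\end{equation}
\end{prop}

\begin{proof}
Put $f=\Pi u$. Then $\|f\|_{W^{m+10,p}}\lesssim K^{10}L\eps^{\kappa/2}\le\eps^{\kappa/3}$, and passing from $L^p$ or $L^\infty$ to $L^2$ costs at most a factor $O(R)$. Analyticity therefore gives $\pa_tf+i\Lambda f=\sum_{n=2}^{n_*}\cN_n(f)+O(\eps^{20})$ in $H^m$, if $n_*$ is large in terms of $A$ and $\kappa$. Hence
$$
(\pa_t+i\Lambda)w=\sum_{n\ge3}\cN_n(f)-d\cB(f)\sum_{n\ge2}\cN_n(f)+O(\eps^{20}).
$$
Substitute $f=w+\cB(f)$ repeatedly, and discard the terms of degree larger than $n_*$. These are $O(R(K^2\eps^{\kappa/2})^{n_*})$.
\end{proof}

The symbol of $\cC_3$ is $-i\mathsf c(k_1,k_2,k_3)$, with $\mathsf c$ real and $|\mathsf c|\lesssim K^4$. We need two more of its properties. Put
$$
\rho_1=\eps^{1/100},\qquad \rho=\rho_1^{10}.
$$
Let $(\chi_j)$ be a smooth partition of unity at scale $\rho_1$ on $\{|k|\le8K\}$, with $O(K^2\rho_1^{-2})$ elements, and pick $\kappa_j\in\operatorname{supp}\chi_j$.

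\begin{lem}\label{lem:cubic}
(i) Let $\mathsf d(k,k')$ be a value of $\mathsf c$ in which one frequency is $k$ and the other two are $k'$ and $-k'$, with opposite signs $\iota$. With $\varsigma=\min(1,|k|,|k\pm k'|)$,
$$
|\mathsf d|\lesssim K^C|k|^{\frac12},\qquad |\pa_k^\alpha\mathsf d|\lesssim K^C\varsigma^{\frac12-|\alpha|}\quad(|\alpha|=1,2).
$$
(ii) For the signs $(+,+,-)$, with $\mathsf c$ symmetrized in $k_1,k_2$, put $\mathsf c_{jl}=\mathsf c(\kappa_j,\kappa_l,-\kappa_l)$ and $\mathsf c^0(k,k')=\sum_{j,l}\mathsf c_{jl}\chi_j(k)\chi_l(k')$. If $|\varpi|,|\varpi'|\le\rho$, then
$$
R^{-4}\sum_{k,k'}\big|\mathsf c(k,k'+\varpi,-k'+\varpi')-\mathsf c^0(k,k')\big|^2\lesssim K^C\rho_1 .
$$
\end{lem}

\begin{proof}
Up to smooth cutoffs, the symbol of $\cN_3$ is a sum of products of homogeneous functions, of degree at least $\frac12$, of partial sums of the frequencies. One factor always depends on the total sum. So this symbol satisfies (i) and is $C^{1/2}$ with norm $O(K^C)$. The rest of $\mathsf c$ consists of three products $\beta\,\mathsf n$, according to which pair of inputs enters $\cN_2$.

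In (i), the product for the pair $(k',-k')$ vanishes. In the other two, $\beta$ and $\mathsf n$ involve the same three frequencies $k,k',k\pm k'$, and \eqref{symb2} gives the claim.

In (ii), the product for the pair $(k_2,k_3)$ is $O(K^2\rho^{1/2})$. Discard the set where one of $|k|,|k'|,|k\pm k'|$ is below $\rho_1^{1/2}$; its measure is $O(K^2\rho_1)$. Elsewhere the other two products have gradient $O(K^C\rho_1^{-1/2})$, so they vary by $O(K^C\rho_1^{1/2})$ over distances $O(\rho_1)$.
\end{proof}

\subsection{The renormalized linear flow}

Since $\E[\hat u_0(k)\hat u_0(k')]=0$, and $\E[\hat u_0(k)\overline{\hat u_0(k')}]$ is real and diagonal, we may define real symbols $\Gamma,\Gamma'$ by
\begin{equation}\label{Gamma}
\E\big[d\cC_3(\Pi u_0)\big]f=-i\eps^2\big(\Gamma(D)f+\Gamma'(D)\bar f\,\big).
\end{equation}
Both are finite combinations of sums $R^{-2}\sum_{k'}S(k')\chi(k'/K)^2\mathsf d(k,k')$. They are supported in $|k|\le2K$ and bounded by $O(K^C|k|^{1/2})$. This defines $\tL$ in \eqref{model}.

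For signs $\iota_j$ and $k=k_1+k_2+k_3$, put $\Omega=\Lambda(k)-\sum_j\iota_j\Lambda(k_j)$, and let $\widetilde\Omega=\tL(k)-\sum_j\iota_j\tL(\iota_jk_j)$. Since $|\widetilde\Omega-\Omega|\le L^C/T$,
\begin{equation}\label{osc}
\Big|\int_{t_1}^{t_2}e^{it\widetilde\Omega}dt\Big|\lesssim L^C\,T\la T\Omega\ra^{-1},\qquad 0\le t_1\le t_2\le T .
\end{equation}

\begin{lem}[\bf Dispersion]\label{lem:disp}
If $f$ has frequencies $O(K)$ and $|t|\le T$, then
\begin{equation}\label{disp}
\|e^{-it\tL}f\|_\infty\lesssim L^C\la t\ra^{-1}\|f\|_1,\qquad \|e^{-it\tL}f\|_{L^2([0,T];L^\infty)}\lesssim L^C\|f\| .
\end{equation}
Moreover
\begin{equation}\label{count}
R^{-6}\sum_{|k_1|,|k_2|,|k_3|\le4K}T^2\la T\Omega\ra^{-2}\lesssim L^C\,T .
\end{equation}
\end{lem}

\begin{proof}
By stationary phase, the kernel of $e^{-it\Lambda}$ on $\R^2$ at frequency $\lambda$ is $O(\lambda^2\la t\lambda^{1/2}\ra^{-1})$. It decays rapidly beyond $|x|\sim|t|\lambda^{-1/2}+\lambda^{-1}$. For $|t|\le R$ and $\lambda\gtrsim1/R$, periodization costs a factor $1+\lambda^{-1}$. Summing over $\lambda$, the kernel $\mathsf k_t$ of $e^{-it\Lambda}\chi(D/CK)$ on $\T$ satisfies $\|\mathsf k_t\|_\infty\lesssim K^2\la t\ra^{-1}$.

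By Lemma \ref{lem:cubic}(i), $\pa\Gamma\in L^{5/2}(\R^2)$ and $\pa^2\Gamma\in L^{5/4}(\R^2)$, with norms $O(K^C)$. Hence $\|e^{-it\eps^2\Gamma}-1\|_{W^{2,5/4}}\lesssim L^C$ for $|t|\le T$. By the Hausdorff--Young inequality this multiplier has a kernel of $L^1$ norm $O(L^C)$. This gives the first bound in \eqref{disp}. The second follows by the $TT^*$ argument, with a loss of $\log T$.

For \eqref{count}, majorize $\la y\ra^{-2}$ by a multiple of its convolution with the Fej\'er kernel. That function has a bounded Fourier transform supported in $[-1,1]$. Insert the cutoffs $\chi(\cdot/CK)$ in all four frequencies. The sum is then at most a constant times
\[
T\int_{-T}^T\int_{\T}|\mathsf k_t|^4\,dx\,dt\le T\int_{-T}^T\|\mathsf k_t\|_\infty^2\|\mathsf k_t\|^2\,dt\lesssim K^6T .\qedhere
\]
\end{proof}

\part{Probabilistic formation of rogue waves}\label{partII}

\section{The main approximation theorem}

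\begin{thm}\label{thm:approx}
Let $\eps\le H\le L\eps^\kappa$. There is an event $\mathcal G_H$, of probability at least $1-e^{-H^2/\eps^2}$, on which \eqref{ww}, \eqref{data} has a smooth solution on $[0,T]$ and, for $0\le t\le T$,
\begin{equation}\label{approx}
|u_1(t)|_\infty\le L^CH,\qquad
\big\|u(t)-u_1(t)-\cB(\Pi u_1(t))\big\|_\infty\le L^CH\Big(\eps+H^2+\frac H{1+t}\Big).
\end{equation}
\end{thm}

This is proved in Sections \ref{sec:typical} and \ref{sec:pert}. We first deduce the results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\lambda=h_1/\sigma\eps$, $\mathcal G=\mathcal G_{Lh_1}$ and $\phi(y)=y+\frac12\bar ky^2$. Then $\P(\mathcal G^c)\le\eps\overline\Phi(2\lambda)$. Let $\sD'\subset\sD$ be an $\eps^{10}$-net with $\eps^{-O(1)}$ points, and put $M'=\max_{\sD'}\eta_1$.

\smallskip
{\sc Step 1: regression.} For $P=(t_P,x_P)\in\sD'$ write
$$
u_1=\eta_1(P)\,\Psi_P+u_P^\perp,\qquad
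\Psi_P(t,x)=\sigma^{-2}R^{-2}\sum_{k\ne0}S(k)e^{ik\cdot(x-x_P)-i\tL(k)(t-t_P)} .
$$
A covariance computation shows that $u_P^\perp$ is independent of $\eta_1(P)$. Let $Z_P=\sup_{[0,T]\times\T}|u_P^\perp|$. Its mean is $O(\eps\sqrt{\log(1/\eps)})$. By Gaussian concentration there is $c_0>0$ such that
\begin{equation}\label{Ztail}
\P(Z_P>y)\le e^{-c_0y^2/\eps^2}\qquad\text{for }y\ge L\eps .
\end{equation}
By Lemma \ref{lem:kernel} and the decay of $S$, we have $\Re\cB(\Pi\Psi_P)(P)=\frac12\bar k+O(\eps^{10})$. On $\mathcal G$ the functions $u_1$ and $\cB(\Pi u_1)$ are $L^C$-Lipschitz in $(t,x)$, and $Z_P\le L^Ch_1$. Expanding the quadratic map $\cB$ in \eqref{approx}, we find an absolute constant $C_1$ such that, on $\mathcal G$,
\begin{equation}\label{pathwise}
\big|\eta(P_*)-\phi(\eta_1(P))\big|\le L^{C_1}h_1(\fe+Z_P)\qquad\text{if }P_*\in\sD,\ |P_*-P|\le\eps^{10}.
\end{equation}
On $\mathcal G$ we also have $|\eta_1|\ll1$, so $\phi'\ge\frac12$ on the relevant range.

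\smallskip
{\sc Step 2: comparison.} Put $y_0=L^{C_1+1}\fe$, $\Delta=4L^{C_1}h_1y_0\le h_1$, and $\mathsf p_\pm=\P(M'\ge h_1\pm\Delta)$.

Suppose that $\mathcal G$ and $\mathfrak R_\sD(h)$ occur and that $M'<h_1-\Delta$. By \eqref{pathwise}, there are $P\in\sD'$ and $y=2^jy_0$, $j\ge0$, such that $Z_P>y$ and $\eta_1(P)\ge h_1-6L^{C_1}h_1y$. We use independence, \eqref{Ztail}, and the inequality $\overline\Phi(\lambda-z)\le e^{(\lambda+1)z}\overline\Phi(\lambda)$ for $z\ge0$. For fixed $P$ and $y$, the probability is at most
$$
\overline\Phi(\lambda)\exp\Big(O\big(L^{C_1}h_1^2y/\eps^2\big)-c_0y^2/\eps^2\Big)\le\overline\Phi(\lambda)\,e^{-c_0y^2/2\eps^2},
$$
because $y\ge L^{C_1+1}h_1^2$. Since also $y\ge L\eps$, the sum over $P$ and $j$ is at most $\eps\overline\Phi(\lambda)\le\eps\,\mathsf p_-$. Thus $\P(\mathfrak R_\sD(h))\le(1+2\eps)\mathsf p_-$.

Conversely, suppose that $\mathcal G$ occurs and that some $P\in\sD'$ has $\eta_1(P)\ge h_1+\Delta$ and $Z_P\le y_0$. Then $\eta(P)\ge h$ by \eqref{pathwise}. The probability that some $P$ has $\eta_1(P)\ge h_1+\Delta$ and $Z_P>y_0$ is at most $\eps\,\mathsf p_+$, by independence. Thus $\P(\mathfrak R_\sD(h))\ge(1-2\eps)\mathsf p_+$.

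Since $M'\le\max_\sD\eta_1\le M'+\Delta$ on $\mathcal G$, the same two bounds hold for $\P(\max_\sD\eta_1\ge h_1)$.

\smallskip
{\sc Step 3: changing the level.} We use an observation of Ylvisaker \cite{Ylv}. Let $\zeta_1,\dots,\zeta_n$ be the distinct variables among the $\eta_1(P)/\sigma\eps$, let $r_{ij}$ be their correlations, and let $\varphi$ be the standard normal density. Their maximum $\zeta$ has density $\varphi(y)Q(y)$, where
$$
Q(y)=\sum_i\P\big(\zeta_j-r_{ij}\zeta_i\le(1-r_{ij})y\ \text{ for all }j\ne i\big)
$$
is nondecreasing and at most $n$. Hence, for $z=(h_1+\Delta)/\sigma\eps\le2\lambda$ and $z'=2\Delta/\sigma\eps\le2\lambda$,
$$
\mathsf p_-=\int_z^\infty\varphi(y-z')Q(y-z')\,dy\le\int_z^\infty e^{z'y}\varphi(y)Q(y)\,dy\le e^{L\lambda z'}\mathsf p_++\eps\overline\Phi(2\lambda).
$$
In the last step we split the integral at $y=L\lambda$. Now $\overline\Phi(2\lambda)\le\mathsf p_+$ and $\eps+L\lambda z'\le L^Ch_1^2\fe/\eps^2$. This proves \eqref{main}.
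\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In (i), the right side of \eqref{main} is at most $3\eps^{2\kappa-\theta}$. In (ii), it is $O(\eps^{\kappa-\theta}h^3/\eps^2)$, while
$$
\log\overline\Phi(h_1/\sigma\eps)-\log\overline\Phi(h/\sigma\eps)=(1+o(1))\,h(h-h_1)/\sigma^2\eps^2 .
$$
In (iii), it is $o(h^2/\eps^2)$. A one-point lower bound and Gaussian concentration give $\log\P(\max_\sD\eta_1\ge h_1)=-(1+o(1))\lambda^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
Keep the notation above and put $\delta=\eps^{\kappa/5}$. The proof of Theorem \ref{thm:main} gives $\P(\mathfrak R_\sD(h))\ge\exp(-\frac12\lambda^2(1+\eps^{\kappa/2}))$. Consider the events
$$
\{\eta_1(P)>(1+\delta)h_1\},\qquad \{\eta_1(P)\ge(1-\eps^{\kappa/2})h_1,\ Z_P>\delta h_1\},\qquad P\in\sD' .
$$
By independence and \eqref{Ztail}, each has probability at most $\exp(-\frac12\lambda^2(1+c_1\delta^2))$ for some $c_1>0$. We have $\delta^2\gg\eps^{\kappa/2}$ and $\lambda^2\delta^2\gtrsim\eps^{-\kappa}$. So these events and $\mathcal G^c$ have total probability at most $\eps\P(\mathfrak R_\sD(h))$. We work outside them.

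There $|\eta-\eta_1|\le L^Ch_1^2\ll\eps^{\kappa/2}h_1$ everywhere. If $\eta(t_*,x_*)\ge h$, the nearest point $P\in\sD'$ therefore has $|\eta_1(P)-h_1|\le\delta h_1$ and $Z_P\le\delta h_1$. Hence $\eta=h\Re\Psi_P+O(\delta h)$.

Finally, replacing $\tL$ by $\Lambda$ changes $\Psi_P$ by at most $L^C\min(\eps^2|t-t_P|,|t-t_P|^{-1})+O(\eps^{10})$. This follows from \eqref{disp} and its analogue for $\Lambda$, and the bound is $O(L^C\eps)$.
\end{proof}

\section{The typical sea}\label{sec:typical}

We write $Z\prec\alpha$ if $(\E|Z|^q)^{1/q}\lesssim_qL^C\alpha$ for all $q<\infty$. We use the following consequence of hypercontractivity and Morrey's inequality.

\smallskip\noindent
(P) \emph{Let $Z(y)$ be a polynomial in $g$ of bounded degree, with values in a normed space, where $y$ ranges over a box of bounded dimension and size $\eps^{-O(1)}$. Suppose that $\E\|\pa_yZ\|\le\eps^{-O(1)}$ and $\E\|Z(y)\|\le\alpha$, where $\alpha\ge\eps^{O(1)}$. Then all moments of $\sup_y\|Z(y)\|$ are $O(L\alpha)$.}
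\smallskip

The crude bound on $\pa_yZ$ is immediate in every application below. Put
$$
b=\Pi u_1,\qquad \cW(t)=d\cC_3(b(t))+i\eps^2\Gamma,\qquad \cD F(t)=\int_0^te^{-i(t-t')\tL}F(t')\,dt',\qquad \cI=\cD\cW .
$$
We regard $\cI$ as an operator on $\mathcal X=C([0,T];H^m)$. By (P), $\|b\|_{W^{2m,\infty}}\prec\eps$ uniformly in time. So $\cW$ has norm $\prec\eps^2$ on $H^j$ for $0\le j\le2m$, and $\|\cI\|\prec1$.

Let colons denote Wick ordering. By \eqref{Gamma},
\begin{equation}\label{wick}
\cW f={:}d\cC_3(b){:}\,f-i\eps^2\Gamma'\bar f,\qquad \cC_3(b)+i\eps^2\Gamma b={:}\cC_3(b){:}-i\eps^2\Gamma'\bar b .
\end{equation}
In a Duhamel integral over any subinterval of $[0,T]$, the terms with $\Gamma'$ produce the bounded multiplier
\begin{equation}\label{Gammaprime}
\eps^2\Gamma'(k)\int e^{it(\tL(k)+\tL(-k))}dt=O(K^C\eps^2),
\end{equation}
since $|\Gamma'|\lesssim K^C|k|^{1/2}$ and $\tL(k)+\tL(-k)\ge|k|^{1/2}$.

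\subsection{Linear stability}

Put $g_k^+=g_k$ and $g^-_k=\overline{g_{-k}}$.

\begin{lem}\label{lem:tensor}
Let all frequencies be $O(K)$, let $\mathsf t$ be deterministic, and let
$$
\widehat{\mathcal Tf}(k)=R^{-2}\sum_{k_1+k_2+k_3=k}\mathsf t(k_1,k_2,k_3)\,{:}g^{\iota_1}_{k_1}g^{\iota_2}_{k_2}{:}\,\widehat{f^{\iota_3}}(k_3).
$$
Suppose that $R^{-4}\sum_{k_1,k_2}|\mathsf t|^2\le\alpha^2$ whenever one of $k_3$, $k_1+k_3$, $k_2+k_3$, $k$ is held fixed. Then $\|\mathcal T\|_{L^2\to L^2}\prec\alpha$.
\end{lem}

\begin{proof}
We use the random tensor estimate, which follows from decoupling and the noncommutative Khintchine inequality \cite{HP,DNY,BLNH,Kan}. It bounds the moments of the norm of a Wick-ordered second-order matrix chaos by a logarithm of the dimensions times the largest norm of four flattenings. These are obtained by attaching each of $k_1,k_2$ to either the input or the output index. Each flattening here is block diagonal with respect to one of the four listed quantities. We bound each block by its Hilbert--Schmidt norm.
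\end{proof}

\begin{lem}\label{lem:sublevel}
Let $\Theta(k)=\Lambda(k)+\iota\Lambda(k-\varpi)$ with $|\varpi|\lesssim K$, and suppose that $\iota=+$ or $|\varpi|\ge\rho$. Then, for all $\alpha\in\R$,
$$
R^{-2}\#\{|k|\lesssim K:\ |\Theta(k)-\alpha|\le\eps\}\lesssim K^C\rho^2 .
$$
\end{lem}

\begin{proof}
The map $\nabla\Lambda$ is odd, and $|\nabla\Lambda(k)-\nabla\Lambda(k')|\gtrsim K^{-3/2}|k-k'|$ for $|k|,|k'|\lesssim K$. Remove the discs of radius $\rho$ around $0$, $\varpi$ and $\varpi/2$. Outside them, $|\nabla\Theta|\gtrsim\rho K^{-3/2}$ and $|\nabla^2\Theta|\lesssim\rho^{-3/2}$. So on each square of side $\rho^3$, one partial derivative stays $\gtrsim\rho K^{-3/2}$ in absolute value. The proportion of lattice points of such a square with $|\Theta-\alpha|\le\eps$ is $\lesssim\rho^{-3}(K^{3/2}\eps/\rho+1/R)\le\rho^2$.
\end{proof}

\begin{prop}[\bf Linear stability]\label{prop:stab}
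We have $\|\cI^3\|_{\mathcal X\to\mathcal X}\prec\eps^{1/400}$.
\end{prop}

\begin{proof}
Let $b_j=\chi_j(D)b$ and $\Pi_\rho=\chi(D/\rho)$. The modulational part of $\cW$ is
$$
\cW^0f=-4i\sum_{j,l}\mathsf c_{jl}\,b_j\,\Pi_\rho\Re(\bar b_lf).
$$
The mean of $\cW^0$ is a multiplier of size $O(K^C\eps^2\rho^2)$. Lemma \ref{lem:tensor} then gives $\|\cW^0\|\prec\eps^2$. A tilde will denote conjugation by the linear flow, as in $\widetilde\cW(t)=e^{it\tL}\cW(t)e^{-it\tL}$. Norms are on $L^2$ in Steps 1 and 2.

\smallskip
{\sc Step 1: $\cW-\cW^0$ averages out.} We claim that
\begin{equation}\label{step1}
\Big\|\int_{t_1}^{t_2}(\widetilde\cW-\widetilde\cW^0)\,dt\Big\|\prec\rho_1^{1/2},\qquad 0\le t_1\le t_2\le T .
\end{equation}
The means are acceptable, by \eqref{Gammaprime} and the bound just stated. By \eqref{osc}, the Wick-ordered part is a finite sum of operators as in Lemma \ref{lem:tensor}, with
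$$
|\mathsf t|\lesssim L^C\la T\Omega\ra^{-1}|\mathsf c^\sharp| .
$$
Here $\mathsf c^\sharp=O(K^C)$ is the symbol of $\cW-\cW^0$, and $k_3$ is the frequency of $f^{\iota_3}$. Where $|\Omega|\ge\eps$ we have $\la T\Omega\ra^{-1}\le\eps$. We show that the rest contributes $O(L^C\rho_1)$ to each of the four mean squares.

Suppose that $k_3$ or $k$ is fixed. Discard the $k_2$ with $|k_2+k_3|<\rho$, respectively $|k-k_2|<\rho$. For the other $k_2$, apply Lemma \ref{lem:sublevel} in the variable $k_1$. The set $\{|\Omega|\le\eps\}$ then has measure $O(K^C\rho^2)$.

Suppose that $\varpi=k_1+k_3$ is fixed; the case of $k_2+k_3$ is symmetric. Then
$$
\Omega=\big[\Lambda(k_2+\varpi)-\iota_2\Lambda(k_2)\big]-\big[\iota_1\Lambda(k_1)+\iota_3\Lambda(\varpi-k_1)\big].
$$
Lemma \ref{lem:sublevel} applies to one of the two brackets, unless $|\varpi|<\rho$, $\iota_2=+$ and $\iota_1=-\iota_3$. This exceptional case concerns only the $(+,+,-)$ part of $\cC_3$, whose linearization has the two terms $2\mathsf c(b,f,\bar b)$ and $\mathsf c(b,b,\bar f)$. Index the frequencies by their position in $\mathsf c$, and symmetrize the second term. The corresponding symbols of $\cW-\cW^0$ are
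\begin{gather*}
2\mathsf c(k_1,k_2,k_3)-2\chi\big(\tfrac{k_2+k_3}\rho\big)\mathsf c^0(k_1,-k_3),\\
\mathsf c(k_1,k_2,k_3)-\chi\big(\tfrac{k_2+k_3}\rho\big)\mathsf c^0(k_1,k_2)-\chi\big(\tfrac{k_1+k_3}\rho\big)\mathsf c^0(k_2,k_1).
\end{gather*}
In this indexing the exceptional case is that $k_2+k_3$ is fixed and smaller than $\rho$, up to exchanging $k_1$ and $k_2$ in the second line. The last term of the second line is then supported on a set of measure $O(K^2\rho^2)$. The other terms have mean square $O(K^C\rho_1)$, by Lemma \ref{lem:cubic}(ii). This proves \eqref{step1}.

\smallskip
{\sc Step 2: $\cW^0$ is nearly nilpotent.} We claim that
\begin{equation}\label{step2}
\big\|\cW^0(t')\,e^{-i(t'-t'')\tL}\,\cW^0(t'')\big\|\prec\eps^4\rho_1 .
\end{equation}
This operator is a sum of $O(K^8\rho_1^{-8})$ terms. Up to constants of size $O(K^C)$, each has the form $f\mapsto b_j(t')\Im(\mathcal Z\phi)$. Here $\phi=\Pi_\rho\Re(\bar b_{l'}(t'')f)$ is real, has frequencies at most $2\rho$, and
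$$
\mathcal Z\phi=\Pi_\rho\big[\bar b_l(t')\,e^{-i(t'-t'')\tL}(b_{j'}(t'')\phi)\big].
$$
In the Wick-ordered part of $\mathcal Z$ we have $|k_1+k_2|\le4\rho$. So its norm is $\prec\eps^2\rho$, by Lemma \ref{lem:tensor}. The mean of $\mathcal Z$ is the multiplier
$$
\mathsf z(\varpi)=\chi(\varpi/\rho)\sum_kn(k)\,e^{-i(t'-t'')(\tL(k+\varpi)-\tL(k))},\qquad n(k)=\E\big[\overline{\hat b_l(0,k)}\,\hat b_{j'}(0,k)\big]\in\R .
$$
On real functions, $\phi\mapsto\Im(\mathsf z(D)\phi)$ has symbol $\frac1{2i}(\mathsf z(\varpi)-\overline{\mathsf z(-\varpi)})$. Shifting $k$ by $\varpi$ shows that $\overline{\mathsf z(-\varpi)}$ is the same sum as $\mathsf z(\varpi)$, with $n(k+\varpi)$ in place of $n(k)$. For $k\neq0$ we have $n=2\eps^2R^{-2}S\chi(\cdot/K)^2\chi_l\chi_{j'}$. The symbol is therefore $O(K^2\eps^2\rho/\rho_1)$. Since $\|b_j\|_\infty\prec\eps$, the total is $\prec\eps^4\rho\rho_1^{-9}=\eps^4\rho_1$.

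\smallskip
{\sc Step 3: conclusion.} Let
$$
\mathcal L(t_1,t)=\iint_{t_1\le t''\le t'\le t}\widetilde\cW(t')\widetilde\cW(t'')\,dt'\,dt'' ,
$$
and split each factor as $\widetilde\cW^0+(\widetilde\cW-\widetilde\cW^0)$. In a term containing $\widetilde\cW-\widetilde\cW^0$, integrate first in the time of that factor and use \eqref{step1}. For the remaining term use \eqref{step2}. This gives $\|\mathcal L\|_{L^2\to L^2}\prec\eps^{1/200}$. The norm on $H^{2m}$ is $\prec1$, so the norm on $H^m$ is $\prec\eps^{1/400}$ by interpolation. By (P) this holds uniformly in $t_1,t$. Finally,
\[
\cI^3f(t)=e^{-it\tL}\int_0^t\mathcal L(t_1,t)\,e^{it_1\tL}\cW(t_1)f(t_1)\,dt_1 .\qedhere
\]
\end{proof}

\subsection{The set of typical seas}

Put $\tau=L^{10}$, and define
$$
\nu^\circ(t)=\nu[b(t)]-\E\,\nu[b(t)],\qquad
\mathcal J(t_1,t)=\int_{t_1}^te^{-i(t-t')\tL}\cW(t')e^{-it'\tL}\,dt' .
$$

\begin{prop}\label{prop:typical}
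There is a compact set $\mathcal A$ of sequences, with $\P(g\in\mathcal A)\ge\frac12$, on which the following hold for $0\le t_1\le t\le T$.
\begin{itemize}
\item[(a)] $\|u_0\|_{H^{s+1}}\le R$ and $\sup_{[0,2T]}|b|_\infty\le L\eps$.
\item[(b)] $\big[\frac1\tau\int_0^\tau\nu^\circ(t+t')\,dt'\big]_0\le L^4\eps^2\tau^{-1/2}$.
\item[(c)] $\|(1-\cI)^{-1}\|_{\mathcal X\to\mathcal X}\le L^C$.
\item[(d)] $\|\mathcal J(t_1,t)\|_{L^2\to L^\infty}\le L^C\eps$.
\item[(e)] There is a solution $w_b=b+r$ of \eqref{NF}, with frequencies $|k|\le2K$, such that $r(0)=-\cB(b(0))$ and $|r(t)|_\infty\le L^C\eps^2$.
\end{itemize}
\end{prop}

\begin{proof}
By inner regularity it suffices to show that each property fails with probability $o(1)$. Item (a) follows from Markov's inequality and the usual bound for the supremum of a Gaussian field. Item (c) follows from Proposition \ref{prop:stab} and the identity $(1-\cI)^{-1}=(1+\cI+\cI^2)(1-\cI^3)^{-1}$.

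\smallskip
(b) Test the bound $[\nu[u]]_0\lesssim\|u\|_Y^2$ on plane waves. This shows that the symmetrized coefficients of $\nu$ and their $\xi$-derivatives are $O(L^2\la k_1\ra^m\la k_2\ra^m)$. As $S$ is a Schwartz function and $\tau\eps^2|\Gamma|\le1$, each derivative of the average has variance
$$
\lesssim L^4\eps^4R^{-4}\sum_{\pm}\sum_{k_1,k_2}\la k_1\ra^{-10}\la k_2\ra^{-10}\big\la\tau(\Lambda(k_1)\pm\Lambda(k_2))\big\ra^{-2}\lesssim L^4\eps^4\tau^{-1}.
$$
The last step is a count of lattice points in annuli. By homogeneity only $\xi$ in a bounded annulus matters. Now apply (P) and Markov's inequality.

\smallskip
(d) The term with $\Gamma'$ is handled by \eqref{Gammaprime} and Bernstein's inequality. The rest has the form $\sum_{\iota_3,k_3}Z_{\iota_3}(k_3,x)\widehat{f^{\iota_3}}(k_3)$, where $Z$ belongs to the second Wiener chaos. At a point $x$, this is $\lesssim(R^{-2}\sum|Z|^2)^{1/2}\|f\|$. By \eqref{osc} and \eqref{count},
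$$
\E\,R^{-2}\sum|Z|^2\lesssim L^C\eps^4T\le L^C\eps^2 .
$$
Apply (P) in the variables $(t_1,t,x)$.

\smallskip
(e) Call a random field \emph{stationary} if it is a polynomial of bounded degree in $g$ and commutes with the action of translations on $g$. For such a field $f$, the law of $\pa^\alpha f(t,x)$ does not depend on $x$. By (P), the bounds $\|f\|_{\mathcal X}\prec R\alpha$ and $\sup_t|f|_\infty\prec\alpha$ are then equivalent. We abbreviate them as $f\prec\alpha$.

The equation for $r$, without error term, is $r=r_*+\cI r+\cD F(r)$, where
\begin{gather*}
r_*=-e^{-it\tL}\cB(b(0))+\cD\big(\cC_3(b)+i\eps^2\Gamma b\big),\\
F(r)=\cC(b+r)-\cC_3(b)-d\cC_3(b)r .
\end{gather*}
By \eqref{osc} and \eqref{count}, the derivatives of order at most $m$ of $\cD{:}\cC_3(b){:}$ have variance $O(L^C\eps^6T)$. Here the derivatives are absorbed by the decay of $S$. With \eqref{wick} and \eqref{Gammaprime} this gives $r_*\prec\eps^2$.

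If $r,r'\prec\eps^2$ are stationary and $r-r'\prec\alpha$, admissibility gives
$$
\cD F(r)\prec T\eps^4\prec\eps^2,\qquad \cD(F(r)-F(r'))\prec T\eps^3\alpha\prec\eps\alpha .
$$
Let $J$ be large and $\mathcal R=\sum_{j<3J}\cI^j$. By Proposition \ref{prop:stab}, $\|\mathcal R\|\prec1$, with an exponent $C$ independent of $J$. Define the stationary fields $r_0=0$ and $r_{j+1}=\mathcal R(r_*+\cD F(r_j))$. Each step gains a factor $L^C\eps$. So $r_j\prec\eps^2$ and $r_{j+1}-r_j\prec\eps^{2+j/2}$.

Finally put $r=r_*+\cI r_J+\cD F(r_J)$. Then
$$
r-r_J=\cI^{3J}\big(r_*+\cD F(r_{J-1})\big)+\cD\big(F(r_J)-F(r_{J-1})\big)\prec\eps^{J/800}.
$$
Hence $b+r$ solves \eqref{NF} with $e=\cW(r_J-r)+F(r_J)-F(r)$. For $J$ large in terms of $A$, we have $\sup_t|e|_2\le\eps^{10}$ with probability $1-o(1)$.
\end{proof}

\section{Rogue waves on top of a typical sea}\label{sec:pert}

We now prove Theorem \ref{thm:approx}. Let $\mathcal G_H$ be the event that $u_0$ is smooth and that $g=g'+g''$ with $g'\in\mathcal A$ and $\|g''\|_{\ell^2}\le H/\eps$. Borell's inequality \cite{Bor} says that the Cameron--Martin neighbourhood of radius $y$ of a set of Gaussian measure at least $\frac12$ has measure at least $1-\overline\Phi(y)$. Here $y=\sqrt2H/\eps$, so $\P(\mathcal G_H)\ge1-e^{-H^2/\eps^2}$.

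From now on the argument is deterministic. The objects $b,r,w_b,\cW,\cI,\mathcal J,\nu^\circ$ are those attached to $g'$. Let $v_0$ be the part of $u_0$ that comes from $g''$. Then $\|v_0\|_{H^{s+1}}\lesssim H$. For $N$ large, Proposition \ref{prop:typical}(a) gives
\begin{equation}\label{u1split}
\Pi u_1=b+e^{-it\tL}\Pi v_0,\qquad |u_1-\Pi u_1|_\infty\le\eps^{10}.
\end{equation}
This proves the first bound in \eqref{approx}.

We argue by continuity. Suppose that the solution exists on $[0,T']$, where $T'\le T$, and that
\begin{equation}\label{boot}
\sup_{[0,T']}|u-b|_\infty\le\eps^{\kappa/2},\qquad \int_0^{T'}|u-b|_\infty^2\,dt\le\eps^\kappa .
\end{equation}
This holds for small $T'$. We shall improve both bounds.

\paragraph{Step 1: high frequencies.} Let $\mu(t)=\int_0^\tau(1-t'/\tau)\,\nu^\circ(t+t')\,dt'$. Then
$$
\pa_t\mu=-\nu^\circ+\frac1\tau\int_0^\tau\nu^\circ(t+t')\,dt',\qquad [\mu]_0\lesssim L^{14}\eps^2 .
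$$
The mean $\E\,\nu[b]$ is a purely imaginary Fourier multiplier, so $\Re\la\Op(\E\,\nu[b])U,U\ra=0$. Put
$$
\mathcal E^2=E+\Re\la\Op(\mu)U,U\ra+\|u_0\|^2\approx\|U\|^2+\|u_0\|^2 .
$$
With $\lambda=L^{30}$, we have $\|U\|_{H^{-1/2}}\lesssim\lambda^{-1/2}\|U\|+\lambda^N\ell$. Interpolation and \eqref{equiv} give $\ell\lesssim R^{1/25}\mathcal E^{24/25}$. Combining \eqref{energy}, \eqref{weight} and Proposition \ref{prop:typical}(b), we get
$$
\frac d{dt}\mathcal E^2\lesssim\mathsf f(t)\,\mathcal E^2+\lambda^NR^{1/25}\mathcal E^{49/25},
$$
where
$$
\mathsf f=L^4\eps^2\tau^{-\frac12}+\lambda^{-\frac12}\big(\|u\|_Y^2+L^{14}\eps^2\big)+\|u-b\|_Y\big(\|u\|_Y+\|b\|_Y\big)+\|u\|_Y^3+L^{14}\eps^2\|u\|_Y .
$$
By \eqref{boot}, $\int\|u\|_Y^2\,dt\lesssim L^5$. So the first two terms of $\mathsf f$ have integral $O(1)$. By \eqref{boot} and the Cauchy--Schwarz inequality, the others have integral $O(L^C\eps^{\kappa/2})$. Gronwall's lemma yields $\mathcal E\lesssim(\lambda^NT)^{25}R$. Hence, for $N$ large in terms of $A$ and $c$,
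$$
\|u-\Pi u\|_{H^{m+20}}\lesssim K^{-4N}\mathcal E\lesssim L^{-50N}T^{25}R\ll R^{-10}.
$$
Thus Proposition \ref{prop:NF} applies.

\paragraph{Step 2: the perturbation has small energy.} Let $v=w-w_b$. From $\Pi u=w+\cB(\Pi u)$ and Proposition \ref{prop:typical}(e),
\begin{equation}\label{vu}
|v|_\infty\lesssim|u-b|_\infty+L^C\eps^2,\qquad |u-b|_\infty\lesssim|v|_\infty+L^C\eps^2 .
\end{equation}
The initial value is
\begin{equation}\label{v0}
v(0)=\Pi v_0-\cB(\Pi v_0)-d\cB(b(0))\Pi v_0,\qquad |v(0)|_2\lesssim H .
\end{equation}
Subtracting the two equations \eqref{NF} gives $\pa_tv+i\tL v=\cW v+F_1+F_2$. Here $F_1$ is $(d\cC(w_b)-d\cC_3(b))v$ plus the two error terms, and $F_2$ collects the terms at least quadratic in $v$. By admissibility,
\begin{equation}\label{F12}
\begin{gathered}
|F_1|_2\lesssim L^C\eps^3|v|_2+\eps^{10},\\
|F_2|_2\lesssim L^C(\eps+|v|_\infty)|v|_\infty|v|_2,\qquad \|F_2\|_1\lesssim L^C(\eps+|v|_\infty)|v|_2^2 .
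\end{gathered}
\end{equation}
By \eqref{boot} and \eqref{vu}, $\int_0^{T'}|F_1+F_2|_2\,dt\lesssim L^C\eps^{\kappa/2}\sup|v|_2+\eps^7$. Now
$$
v=(1-\cI)^{-1}\big[e^{-it\tL}v(0)+\cD(F_1+F_2)\big],
$$
and $\cI$ is a Volterra operator. So Proposition \ref{prop:typical}(c) gives
\begin{equation}\label{vbound}
\sup_{[0,T']}|v|_2+\int_0^{T'}|(\pa_t+i\tL)v|_2\,dt\le L^CH .
\end{equation}
By Bernstein's inequality, \eqref{disp} and Minkowski's inequality, $\sup|v|_\infty\le L^CH$ and $\int|v|_\infty^2\,dt\le L^CH^2$. In view of \eqref{vu}, this improves both bounds in \eqref{boot}. The solution therefore exists on $[0,T]$, and \eqref{vbound} holds there.

\paragraph{Step 3: pointwise accuracy.} By \eqref{v0},
$$
v(t)-e^{-it\tL}\Pi v_0=-e^{-it\tL}\cB(\Pi v_0)-e^{-it\tL}d\cB(b(0))\Pi v_0+\cD F_1+\cD F_2+\cI v .
$$
We bound the five terms in $L^\infty$.
\begin{itemize}
\item Since $\|\cB(\Pi v_0)\|_1\lesssim K^2H^2$, the first is $O(L^CH^2\la t\ra^{-1})$ by \eqref{disp}.
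\item The second and third are $O(L^C\eps H)$ in $L^2$, hence also in $L^\infty$.
\item By \eqref{F12} and \eqref{disp}, the fourth is $O(L^CH^3\log T)$.
\item For the fifth, write $e^{it'\tL}v(t')$ as the integral of its derivative:
$$
\cI v(t)=\mathcal J(0,t)v(0)+\int_0^t\mathcal J(t_1,t)\,e^{it_1\tL}(\pa_t+i\tL)v(t_1)\,dt_1 .
$$
By Proposition \ref{prop:typical}(d) and \eqref{vbound}, this is $O(L^C\eps H)$.
\end{itemize}
Adding the bound on $r$ and using \eqref{u1split}, we obtain
$$
\|w-\Pi u_1\|_\infty\le L^CH\big(\eps+H^2+H\la t\ra^{-1}\big).
$$
Finally $\Pi u=w+\cB(\Pi u)$, so $\|\Pi u-\Pi u_1\|_\infty\le L^CH^2$. Hence $\|\cB(\Pi u)-\cB(\Pi u_1)\|_\infty\le L^CH^3$. This proves \eqref{approx}.\qed

\appendix

\section{Proof of the energy identity}\label{app:energy}

In this appendix, \emph{analytic} means holomorphic and bounded on a complex ball, with radius and bound independent of $R\ge1$. We use the good unknown as in \cite{Lan,ABZ}. The correction of the cubic terms is in the spirit of \cite{Zhe}, where the data are small in a Sobolev space.

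\subsection{The Dirichlet--Neumann operator}

Put
$$
\gamma(x,\xi)=\big((1+\nabla\eta\cdot\nabla\eta)|\xi|^2-(\nabla\eta\cdot\xi)^2+\chi(\xi)\big)^{1/4},\qquad \gamma_0=\gamma|_{\eta=0}.
$$

\begin{lem}\label{lem:DN}
For each large integer $j$, the following maps are analytic in $\eta\in W^{j,p}$ near zero:
$$
G(\eta)\Lambda^{-1}\in\mathcal L(W^{j,p},W^{j-3,p}),\qquad G(\eta)-\Op(\gamma^2)\in\mathcal L(H^\varsigma)\quad\big(\tfrac12\le\varsigma\le\tfrac32\big).
$$
\end{lem}

\begin{proof}
Flatten the domain to $\mathcal S=\T\times(-\infty,0)$ by $y=z+\chi(z)\eta(x)$. The potential $\varphi$ solves $\dv((I+\mathsf A)\nabla\varphi)=0$, and $G(\eta)\psi=e_3\cdot(I+\mathsf A)\nabla\varphi|_{z=0}$. The matrix $\mathsf A\in W^{j-2,\infty}$ is analytic in $\eta$ and vanishes for $\eta=0$.

Let $\mathcal PF=\nabla f$, where $\Delta f=\dv F$ and $f|_{z=0}=0$. By reflection and the boundedness of Riesz transforms, $\mathcal P$ is bounded on $L^q(\mathcal S)$ for $1<q<\infty$, uniformly in $R$. It commutes with $\pa_x$, and normal derivatives are recovered from the equation. So it is bounded on $W^{j-2,q}(\mathcal S)$. We can therefore solve
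$$
\nabla\varphi=\nabla e^{z|D|}\psi-\mathcal P(\mathsf A\nabla\varphi)
$$
by a Neumann series. The part of $\nabla e^{z|D|}\psi$ at frequency $\lambda$ has $L^q(\mathcal S)$ norm $\lesssim\lambda^{1/2-1/q}\|\Lambda\psi\|_q$. For $q=p>2$ this is summable at low frequencies, and the trace theorem gives the first claim. For $q=2$, orthogonality gives the second claim for $\chi(D)\psi$.

For $f=(1-\chi(D))\psi$, put $\zeta=\nabla\eta$. Let $\mathsf r(x,\xi)$ be the root near $|\xi|$ of $(1+\zeta\cdot\zeta)\mathsf r^2-2i\zeta\cdot\xi\,\mathsf r-|\xi|^2=0$, and put $\varphi^\sharp=\chi(2z)\Op(e^{z\mathsf r})f$. The second-order terms cancel, so
$$
F:=\dv((I+\mathsf A)\nabla\varphi^\sharp)=\Op(\mathsf a_z)\,e^{z|D|/2}f,
$$
where $\mathsf a_z$ is bounded in $S^1_{1,0}$ and vanishes for $z\le-1$. Thus $\|F\|_{L^2(\mathcal S)}\lesssim\|f\|_{H^{1/2}}$, and $F$ is the divergence of $e_3\int_{-1}^zF$, cut off below $z=-1$ up to a smooth-in-$z$ term; equivalently one may take $e_3\int_{-\infty}^zF\in L^2(\mathcal S)$. Since $\varphi-\varphi^\sharp$ vanishes at $z=0$, elliptic regularity gives $\|\nabla(\varphi-\varphi^\sharp)\|_{H^1(\mathcal S)}\lesssim\|f\|_{H^{1/2}}$.

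The conormal derivative of $\varphi^\sharp$ is $\Op((1+\zeta\cdot\zeta)\mathsf r-i\zeta\cdot\xi)f$, and this symbol equals $\gamma^2$ for $|\xi|\ge2$. This proves the case $\varsigma=\frac12$. The commutator of $G(\eta)-\Op(\gamma^2)$ with $\pa_i$ is its derivative in the direction $\pa_i\eta$. This gives $\varsigma=\frac32$, and the other cases follow by interpolation.
\end{proof}

The same construction shows that $\la G(\eta)\psi,\psi\ra\approx\|\Lambda\psi\|^2$ for small real $\eta$. Conservation of the Hamiltonian then gives the last bound in \eqref{equiv}.

\subsection{Reduction to a scalar equation}

Write $G=G(\eta)$ and $\mathcal G(u)=G(\eta)\psi$, and put
$$
B=\frac{\mathcal G+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta,\qquad D_t=\pa_t+V\cdot\nabla,\qquad a=1+D_tB .
$$
Time derivatives are eliminated with \eqref{ww}. So $B,V,a,\gamma$ and their time derivatives are analytic in $u$, with a bounded loss of derivatives. Define
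$$
\sP=\Delta^{s/2}\eta,\qquad \sQ=\Delta^{s/2}\psi-B\sP,\qquad U=\sqrt a\,\sP+i\Op(\gamma)\sQ .
$$
The operator $\Op(\gamma):H^{1/2}\to L^2$ preserves real functions and is invertible by a Neumann series. So $\|U\|\approx\|\sP\|+\|\sQ\|_{H^{1/2}}$, and the remaining bounds in \eqref{equiv} follow.

Call a family of operators \emph{regular} if it has the form $f\mapsto\Op(\mathsf a)f+\Op(\mathsf a')\bar f+\mathcal T'f$, where $\mathsf a,\mathsf a'$ are $1-\chi(\xi)$ times symbols homogeneous of degree zero, $\mathcal T'\in\mathcal L(L^2,H^{1/2})$, and all three are analytic in $u\in W^{11N,p}$.

\begin{lem}\label{lem:scalar}
With $\mathsf h=V\cdot\xi+\sqrt a\,\gamma$, there is a regular family $\mathcal M$, with $\mathcal M(0)=0$, such that
\begin{equation}\label{Ueq}
\pa_tU+i\Op(\mathsf h)U=\mathcal M(u)U+O_{L^2}(\ell).
\end{equation}
\end{lem}

\begin{proof}
For $1\le|\beta|\le s$, put $q_\beta=\pa^\beta\psi-B\pa^\beta\eta$ and $\mathsf m_\beta=\pa^\beta(1+|D|^s)^{-1}$. Up to terms controlled by $\|u\|_{H^1}\le\ell$,
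\begin{equation}\label{jets}
\pa^\beta\eta=\mathsf m_\beta\sP,\qquad \pa^\beta\psi=\mathsf m_\beta(\sQ+B\sP),\qquad q_\beta=\mathsf m_\beta\sQ+[\mathsf m_\beta,B]\sP .
\end{equation}
Thus the first two are pseudodifferential operators of order $|\beta|-s$ applied to $U$, and $q_\beta$ is one of order $|\beta|-s-\frac12$. In each product below we express the factor with the most derivatives by \eqref{jets}. The other factors carry at most $s/2+1$ derivatives, and we treat them as coefficients.

\smallskip
\emph{The first equation.} The shape derivative formula \cite{Lan} reads
$$
d\mathcal G(u)[\dot\eta,\dot\psi]=G(\dot\psi-B\dot\eta)-\dv(V\dot\eta).
$$
By Lemma \ref{lem:DN}, this operator is analytic in $u$. It is pseudodifferential of order one, modulo operators bounded on $H^1$. The chain rule gives
\begin{equation}\label{first}
\pa^\alpha\mathcal G=Gq_\alpha-\dv(V\pa^\alpha\eta)+R_\alpha .
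\end{equation}
Here $R_\alpha$ is a sum of terms $d^n\mathcal G(u)[\pa^{\beta_1}u,\dots,\pa^{\beta_n}u]$, with $n\ge2$ and $1\le|\beta_i|\le|\beta_1|<|\alpha|$. The terms with $|\beta_1|\le s-2$ are bounded in $H^1$ by $\|U\|$. The terms with $|\beta_1|=s-1$ are $(\pa_i\,d\mathcal G)[\pa^{\beta_1}u]$, which are regular operators applied to $U$. Hence $D_t\sP=G\sQ$ plus a regular operator applied to $U$.

\smallskip
\emph{The second equation.} Write it as $\pa_t\psi=-\eta+\mathcal F(\nabla\eta,\nabla\psi,\mathcal G)$. Then
$$
d\mathcal F=B\,d\mathcal G-V\cdot d\nabla\psi+BV\cdot d\nabla\eta .
$$
For $|\alpha|=s$, the chain rule therefore gives $D_tq_\alpha=-a\,\pa^\alpha\eta+R'_\alpha$. The terms of $R'_\alpha$ that contain $s-1$ derivatives of an argument of $\mathcal F$ are multiples of
$$
\pa_iB\,\big(\pa^\beta\mathcal G+V\cdot\nabla\pa^\beta\eta\big)-\pa_iV\cdot\big(\nabla\pa^\beta\psi-B\nabla\pa^\beta\eta\big),\qquad \beta=\alpha-e_i .
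$$
By \eqref{first}, this equals $\pa_iB\,Gq_\beta-\pa_iV\cdot\nabla q_\beta$ modulo $H^1$. It is thus an operator of order $-\frac12$ applied to $U$, modulo $H^1$. All other terms of $R_\alpha'$ are bounded in $H^1$. Hence $\Op(\gamma)(D_t\sQ+a\sP)$ is a regular operator applied to $U$.

\smallskip
Now apply $D_t$ to the definition of $U$. The principal terms are $\sqrt a\,\Op(\gamma)^2\sQ-i\sqrt a\,\Op(\gamma)\sqrt a\,\sP$, which equal $-i\Op(\sqrt a\,\gamma)U$. The new remainders are
$$
(D_t\sqrt a)\sP,\qquad [D_t,\Op(\gamma)]\sQ,\qquad \sqrt a\,(G-\Op(\gamma)^2)\sQ,\qquad [\sqrt a,\Op(\gamma)]\sqrt a\,\sP .
$$
They are regular, by Lemma \ref{lem:DN} and symbolic calculus. At $u=0$ the total remainder is a multiplier supported in $|\xi|\le2$, which we move into the term $O(\ell)$.
\end{proof}

Estimate \eqref{weight} follows from \eqref{Ueq}. Indeed $\mathsf h$ is real, $[\mathsf h-\gamma_0]_1\lesssim\|u\|_Y$, and $[\gamma_0(D),\Op(\mu)]$ has order $-\frac12$.

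\subsection{Correction of the energy}

By \eqref{Ueq},
$$
\frac d{dt}\|U\|^2=\Re\la\mathcal M^\sharp U,U\ra+O(\|U\|\ell),\qquad \mathcal M^\sharp=2\mathcal M+i\big(\Op(\mathsf h)^*-\Op(\mathsf h)\big).
$$
The family $\mathcal M^\sharp$ is regular and vanishes at $u=0$. By Cauchy's estimates, $\mathcal M^\sharp=\mathcal M_1+\mathcal M_2+O(\|u\|_Y^3)$, where $\mathcal M_n$ is regular and homogeneous of degree $n$ in $u$.

\paragraph{Cubic terms.} To first order in $u$ we have $V=\nabla\psi$, $B=|D|\psi$, $a=1-|D|\eta$, $\gamma=\gamma_0$ and $G=|D|+G_1(\eta)$. The proof of Lemma \ref{lem:scalar} shows that $\mathcal M_1$ is a finite sum of operators of the following kinds, composed with Fourier multipliers:
\begin{itemize}
\item multiplication by a derivative of $V$, $B$ or $a$;
\item the commutator of $\gamma_0(D)$ with $V\cdot\nabla$ or with $a$;
\item the bilinear map $G_1$, with one argument a derivative of $u$;
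\item the operator $G_1(\eta)$ itself, acting on $\sQ$.
\end{itemize}
In the first three kinds, $u$ appears with at least half a derivative. For the last one this follows from \eqref{null}. Let $\varpi$ be the frequency of $u^\pm$ and $\xi$ that of $U^\pm$. In the region $|\varpi|\le|\xi|/100$, $|\xi|\ge10$, each of these terms has a classical symbol $\mathsf b_\pm$ with
\begin{equation}\label{bsym}
|\pa_\varpi^\alpha\pa_\xi^{\alpha'}\mathsf b_\pm(\varpi,\xi)|\lesssim\la\varpi\ra^{10N+C}|\varpi|^{\frac12-|\alpha|}|\xi|^{-|\alpha'|}.
\end{equation}
We localize to this region by a paraproduct cutoff. In the complement $|\xi|\lesssim\la\varpi\ra$, so we can move $N+C$ derivatives onto $u$. That part of $\mathcal M_1U$ is $O(\|u\|_Y\|U\|_{H^{-N}})=O(\ell)$ in $L^2$.

Let $\mathsf b_\pm$ now denote the total localized symbol acting on $U$, and $\mathsf b'_\pm$ the one acting on $\bar U$. Set
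$$
\mathsf e_\pm=\frac{i\,\mathsf b_\pm}{\Lambda(\xi+\varpi)-\Lambda(\xi)\mp\Lambda(\varpi)},\qquad
\mathsf e'_\pm=\frac{i\,\mathsf b'_\pm}{\Lambda(\xi+\varpi)+\Lambda(\xi)\mp\Lambda(\varpi)} .
$$
The denominators have sizes $|\varpi|^{1/2}$ and $|\xi|^{1/2}$, and they obey the derivative bounds in \eqref{symb2}. Put $\mathsf e[u](x,\xi)=\sum_\pm\mathsf e_\pm(D,\xi)u^\pm(x)$, and define $\mathsf e'[u]$ likewise. By \eqref{bsym}, Mikhlin's theorem in $L^p$ and Sobolev embedding,
$$
[\mathsf e[u]]_0+[\mathsf e'[u]]_{-1/2}\lesssim\|u\|_{W^{11N,p}} .
$$
Expanding the denominators as $|\xi|\to\infty$ shows that both symbols have homogeneous principal parts, with remainders of order $\frac12$ less. Define
$$
E_1=\Re\la\Op(\mathsf e[u])U+\Op(\mathsf e'[u])\bar U,U\ra .
$$
By construction, the derivative of $E_1$ along the linear flow cancels the localized part of $\Re\la\mathcal M_1U,U\ra$. The remaining terms of $dE_1/dt$ are of three kinds.
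\begin{itemize}
\item The terms $\mathsf e[X(u)]$ and $\mathsf e'[X(u)]$, and the products with $\mathcal M(u)$, have order at most zero.
\item For $\mathsf e$, the real symbol $\mathsf h'=\mathsf h-\gamma_0$ contributes $i(\Op(\mathsf h')^*\Op(\mathsf e)-\Op(\mathsf e)\Op(\mathsf h'))$, which has order zero.
\item For $\mathsf e'$, the transport $V\cdot\nabla$ acts in the same way on $U$ and $\bar U$, so it contributes a commutator of order $-\frac12$ and a term with $\dv V$. The part of $\mathsf h'$ of order $\frac12$ contributes products of order zero.
\end{itemize}
All these terms are analytic in $u$ and vanish to second order. Their symbols have homogeneous principal parts, and their remainders gain half a derivative on one side.

\paragraph{Quartic terms.} Collect the terms of degree two in $u$, including $\mathcal M_2$. Up to the error in \eqref{energy}, we obtain
$$
\frac d{dt}\big(\|U\|^2+E_1\big)=\Re\la\Op(\nu[u])U+\Op(\nu'[u])\bar U,U\ra ,
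$$
where $\nu,\nu'$ are quadratic in $u$, commute with translations, and are homogeneous of degree zero for $|\xi|\ge2$. Put
$$
E_2=\Re\Big\la\Op\Big(\frac{i\,\nu'[u]}{2\gamma_0}\Big)\bar U,U\Big\ra .
$$
Its symbol has order $-\frac12$. Its derivative along $\pa_tU=-i\gamma_0(D)U$ cancels the term with $\nu'$, up to order $-\frac12$. As above, all other contributions fall into the error in \eqref{energy}. So \eqref{energy} holds for $E=\|U\|^2+E_1+E_2$, and $|E_1+E_2|\le\frac12\|U\|^2$ if $\delta_0$ is small.

Finally, the involution $f(x)\mapsto\overline{f(-x)}$ conjugates Fourier coefficients and reverses the flow of \eqref{ww}. It commutes with the definition of $U$ and with the substitutions \eqref{jets}. Hence the multilinear symbols in \eqref{Ueq} are purely imaginary, like those of $X$, and $\mathsf e_\pm,\mathsf e'_\pm$ are real. The quartic terms therefore have purely imaginary symbols, and so does their principal part $\nu$. This completes the proof of Proposition \ref{prop:energy}.\qed

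\section{The second-order kernel}\label{app:kernel}

\begin{lem}\label{lem:kernel}
Let $f=\sum_ka_ke^{ik\cdot x}$, with $a_k$ real and $0<|k|\le K/2$. Then $\Re\cB(f)(0)=\frac12\sum_{k,k'}\mathcal K(k,k')a_ka_{k'}$. Moreover $\frac3{10}\min(|k|,|k'|)\le\mathcal K(k,k')\le2(|k|+|k'|)$.
\end{lem}

\begin{proof}
Consider a linear wave $\eta=\sum_jA_je^{i(k_j\cdot x-\omega_jt)}$ with $\omega_j^2=|k_j|$. Its potential $\psi$ has coefficients $A_j/i\omega_j$. The bound wave $\eta_2=\Re\cB$ is the solution of
$$
\pa_t^2\eta_2+|D|\eta_2=\pa_t\big(G_1(\eta)\psi\big)+\tfrac12|D|\big((|D|\psi)^2-|\nabla\psi|^2\big)
$$
that oscillates with the sum frequencies. With $\omega=\omega_1+\omega_2$, the symmetrized coefficient of $A_1A_2$ in $\eta_2$ is
$$
\frac12\Big(\omega^2-\frac{k_1\cdot k_2}{\omega_1\omega_2}-\omega_1\omega_2\Big)+\frac{\omega^2}{\omega^2-|k_1+k_2|}\Big(\frac{k_1\cdot k_2}{\omega_1\omega_2}-\omega_1\omega_2\Big).
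$$
Here $A_j=a_k/2$. Adding the values for $(k_2,\omega_2)$ and $(-k_2,-\omega_2)$ gives \eqref{kernel}, and the first claim follows. The upper bound is clear, since both fractions in \eqref{kernel} are nonnegative.

For the lower bound, normalize $|k|=1$ and $|k'|=w^2\le1$. Put $x=\frac12(1-\cos\vartheta)$ and $y=1-x$. We have
$$
|k-k'|\ge1-w^2\cos\vartheta,\qquad |k+k'|\le1+w^2\cos\vartheta+\tfrac12w^4 .
$$
Inserting these in \eqref{kernel} gives
\begin{align*}
\mathcal K&\ge1+w^2+w(x-y)-\frac{x(1+w)^2}{1+wx-w^3/4}-\frac{y(1-w)^2}{1-wy}\\
&=w^2\Big[1-xy\Big(\frac y{1+wx}+\frac x{1-wy}\Big)-\frac{x(1+w)}{1+wx}\cdot\frac{w(1+w)}{4+4wx-w^3}\Big].
\end{align*}
The second term in the bracket is at most $y(1-y^2)<0.39$. Since $4+4wx-w^3\ge(3+4x)w$, the third is at most $\frac{2x}{1+x}\cdot\frac2{3+4x}<0.29$.
\end{proof}

\end{document}
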